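\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Reflection Hopf algebras for skew polynomial rings}
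\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Chevalley--Shephard--Todd theorem for semisimple Hopf algebras acting on skew polynomial rings, in every dimension and for all parameters. We classify the reflection Hopf algebras for all Zhang twists of polynomial rings, and in particular for all Artin--Schelter regular algebras of dimension two generated in degree one. We also show that every inner-faithful semisimple Hopf action on a complex division algebra is Hopf--Galois. This answers a question of Cuadra, Etingof and Walton in characteristic zero and proves, for domains, the faithfulness conjecture of Ferraro, Kirkman, Moore and Won. Their conjecture on the degrees of the invariants holds for skew polynomial rings but fails in general.
\end{abstract}

\maketitle

\section*{Introduction}

We work over $\kk=\mathbb{C}$. Let $V$ be a vector space of dimension $d$ and let $P$ be its symmetric algebra. A \emph{reflection} is an element of finite order in $\GL(V)$ whose fixed space is a hyperplane. By the theorem of Shephard and Todd \cite{ST} and Chevalley \cite{Ch}, a finite group $G\subset\GL(V)$ has a polynomial ring of invariants $P^G$ exactly when it is generated by reflections. The degrees of the generators of $P^G$ then have product $|G|$, and the groups that occur are listed in \cite{ST}.

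In noncommutative invariant theory, $P$ is replaced by an Artin--Schelter (AS) regular algebra $A$, and $G$ by a semisimple Hopf algebra $H$ that acts inner-faithfully and preserves the grading. If $A^H$ is AS regular, $H$ is called a \emph{reflection Hopf algebra} for $A$ \cite{KKZ3}. The basic choice of $A$ is a skew polynomial ring $\kk_\bq[x_1,\dots,x_d]$, with relations $x_ix_j=q_{ij}x_jx_i$. For groups acting on these rings, a Chevalley--Shephard--Todd theorem was proved by Kirkman, Kuzmanovich and Zhang \cite{KKZ2}.

For other Hopf algebras, progress has come one class at a time. Ferraro, Kirkman, Moore and Won \cite[Theorem 0.2]{FKMW} showed that Pansera's algebras $H_{2n^2}$ and Masuoka's algebras $\mathcal{A}_{4m}$ and $\mathcal{B}_{4m}$ are reflection Hopf algebras for certain algebras of dimension two or three. They treated Hopf algebras of dimension sixteen in \cite{FKMW2}. For duals of group algebras there are classifications in dimension two by Crawford \cite{Cr1} and in dimension three by Buzaglo and Rogalski \cite{BR}, and further examples in \cite{Cr2}. Actions in dimension two with trivial homological determinant were classified in \cite{CKWZ}; see also \cite{BN}. In \cite{BBJM}, the mystic reflection groups of \cite{KKZ2} were obtained by twisting classical reflection groups.

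Here we fix the algebra and allow $H$ to be any semisimple Hopf algebra. The two kinds of twist in the following statement are defined in Section \ref{sec:twists}.

\begin{theorem}\label{thm:main}
Let $H$ be a semisimple Hopf algebra acting inner-faithfully on $A$ and preserving its grading.
\begin{enumerate}
\item (Theorems \ref{thm:model} and \ref{thm:CST}) Let $A$ be a finite twist of $P$, for instance a skew polynomial ring whose parameters are roots of unity. There are a finite group $G\subset\GL(V)$ and an irreducible projective representation $W$ of $G$ with
\[
A^H\cong(P\otimes\End W)^G,\qquad |G|=(\dim W)^2\dim H.
\]
Let $N$ be generated by the reflections in $G$ that act on $W$ as scalars. Then $|N|\le\dim H$, with equality if and only if $H$ is a reflection Hopf algebra for $A$. In that case $A^H$ is a finite twist of the polynomial ring $P^N$.
\item (Theorem \ref{thm:allq}) Let $A=\kk_\bq[x_1,\dots,x_d]$ with $\bq$ arbitrary. The same matrices define an action of $H$ on a skew polynomial ring $A'$ whose parameters are roots of unity, and $H$ is a reflection Hopf algebra for $A$ if and only if it is one for $A'$.
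\item (Theorems \ref{thm:class} and \ref{thm:Zhangfixed}) Let $A=P^\sigma$ be a Zhang twist. The possible actions correspond bijectively to the $\sigma$-admissible finite groups $G\subset\GL(V)$ of Definition \ref{def:adm}. The fixed ring is AS regular if and only if $G$ is a reflection group normalized by $\sigma^M$, where $M$ is the number of scalars in $G$.
\item (Theorem \ref{thm:dim2}) For AS regular algebras of dimension two generated in degree one, the nontrivial reflection Hopf actions are the classical reflection groups, explicit families built from $\mu_a\times\mu_b$ and $G(m,p,2)$, and exactly $54$ exceptional actions.
\end{enumerate}
\end{theorem}

Part (1) applies to every algebra in \cite[Theorem 0.2]{FKMW}. The two-dimensional actions found there belong to the cases $G(n,1,2)$ and $G(2m,2m,2)$ of part (4).

Two conjectures are made in \cite{FKMW}. Conjecture 1.6 says that an inner-faithful semisimple Hopf action on an AS regular algebra is faithful. Conjecture 0.3 says that, for a reflection Hopf algebra, the degrees of the minimal generators of $A^H$ have product $\dim H$. Both are tied to a question of Cuadra, Etingof and Walton \cite[Question 3.5]{CEW}: is an inner-faithful semisimple Hopf action on a division algebra always Hopf--Galois? This was known for fields \cite{EW1} and for group actions \cite{CE}. Li and Zhu \cite[Theorem 1.4]{LZ} recently proved the corresponding statement, that $A\#H$ is prime, for noetherian AS regular algebras that satisfy a polynomial identity.

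\begin{theorem}
Let $H$ be a semisimple Hopf algebra.
\begin{enumerate}
\item (Theorem \ref{thm:galois}) Every inner-faithful action of $H$ on a division algebra is Hopf--Galois.
\item (Corollary \ref{cor:rank}) Every inner-faithful action of $H$ on an Ore domain, in particular on an AS regular domain, is faithful.
\item (Theorems \ref{thm:CST} and \ref{thm:allq}, Remark \ref{rem:degrees}) The conjecture on degrees holds for skew polynomial rings and for finite twists of $P$. It is false in general, but its Hilbert series form holds for all noetherian AS regular domains.
\end{enumerate}
\end{theorem}

The main step in Theorem \ref{thm:main}(1) is to view a matrix ring over $A\#H$ as a $P$-bimodule, and to diagonalize it by means of a theorem of Motzkin and Taussky. This needs a polynomial ring to be present, and we do not answer the following question.

\begin{question}
Is there a criterion like Theorem \ref{thm:main}(1) for AS regular algebras that are not twists of polynomial rings?
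\end{question}

Section \ref{sec:back} collects background, and Section \ref{sec:domains} treats actions on domains. Finite twists are studied in Section \ref{sec:finite} and general skew polynomial rings in Section \ref{sec:skew}. Section \ref{sec:Zhang} classifies the actions on Zhang twists, and Section \ref{sec:two} gives the list in dimension two.

\section{Background}\label{sec:back}

Our reference for Hopf algebras is \cite{Mo}. We write $H$ for a semisimple Hopf algebra, $K$ for its dual, $S$ for the antipode, and $\Lambda\in H$ for the integral with $\epsilon(\Lambda)=1$. By results of Larson and Radford \cite{LR1,LR2}, $K$ is semisimple, $S^2=\id$, and
\begin{equation}\label{eq:regchar}
\tr(f\mid K)=(\dim H)\,f(\Lambda)\qquad(f\in K),
\end{equation}
where $f$ acts by left multiplication. An \emph{action} of $H$ on $A$ is a module algebra structure, or equivalently a comodule algebra structure $\rho\colon A\to A\otimes K$. It is \emph{inner-faithful} if no nonzero Hopf ideal kills $A$; equivalently, the coefficients of $\rho$ generate $K$ as an algebra. Actions on graded algebras are assumed to preserve the grading.

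\subsection{AS regular algebras and fixed rings}

A connected graded algebra $A$ is \emph{AS regular} if it has finite global and Gelfand--Kirillov dimensions and $\bigoplus_i\operatorname{Ext}^i_A(\kk,A)$ is one-dimensional. We use two known facts.
\begin{enumerate}
\item[(F1)] A noetherian connected graded PI algebra of finite global dimension is an AS regular domain \cite{SZ}.
\item[(F2)] If $H$ acts on a noetherian AS regular domain $A$, then $A^H$ is noetherian and $A$ is a finitely generated $A^H$-module \cite[Sections 4.3 and 4.4]{Mo}. If $A^H$ is AS regular, then $A$ is free over $A^H$ \cite[Lemma 3.3]{KKZ3}. Hence so is $\Hom_H(U,A)$ for every simple $H$-module $U$.
\end{enumerate}
The next lemma is a form of the classical comparison of the two leading terms of a Molien series. All estimates in $t$ refer to $t\to1^-$.

\begin{lemma}\label{lem:degzero}
Let $R$ be a connected graded algebra such that $(1-t)^d\Hilb_R(t)$ has a positive limit. Let $\cM=\bigoplus_{i=1}^rR(-a_i)$ with all $a_i\ge0$. If
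\[
\Hilb_\cM(t)-c\Hilb_R(t)=o\big((1-t)^{1-d}\big)
\]
for some $c>0$, then $\cM_0\ne0$.
\end{lemma}

\begin{proof}
The polynomial $\sum t^{a_i}-c$ is $o(1-t)$. Thus $r=c>0$ and $\sum a_i=0$.
\end{proof}

\subsection{Twists of polynomial rings}\label{sec:twists}

Let a finite group $G$ act by graded automorphisms on a polynomial ring $P'$ whose variables have positive degrees. For a $2$-cocycle $c$ with values in $\kk^\times$, write $\kk_cG$ for the twisted group algebra and $P'*_cG$ for the crossed product. If $e\in\kk_cG$ is a primitive idempotent, then $W=e\,\kk_cG$ is an irreducible projective representation of $G$. Computing the endomorphisms of the right module $e(P'*_cG)=W\otimes P'$ gives
\begin{equation}\label{eq:corner}
e(P'*_cG)e\cong(P'\otimes\End W)^G.
\end{equation}

\begin{definition}
A \emph{finite twist} of $P'$ is an algebra $A=(P'\otimes\End W)^T$, where $T$ is a finite group acting as above and $W$ is an irreducible projective representation with $|T|=(\dim W)^2$.
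\end{definition}

Put $n=\dim W$. Then $\kk_cT\cong M_n(\kk)$, and so
\begin{equation}\label{eq:matrix}
M_n(A)\cong P'*_cT
\end{equation}
as graded algebras. By (F1), $A$ is an AS regular domain. It has the same Hilbert series as $P'$. Comparing the positive parts of the two sides of \eqref{eq:matrix} modulo their squares shows that $A$ and $P'$ have minimal generators in the same degrees.

A skew polynomial ring whose parameters are roots of unity is a finite twist of $P$. Indeed, let $Y$ be the finite quotient of $\ZZ^d$ by the radical of the bicharacter $\bq$, and let $T=\Hom(Y,\kk^\times)$ act diagonally on $V$. The twisted group algebra of $Y$ with commutator $\bq$ is a matrix algebra $\End W$ of dimension $|T|$. The skew polynomial ring is $\bigoplus_{y\in Y}P_y\otimes(\End W)_y$, which is the fixed ring of $T$ when $T$ acts on $(\End W)_y$ by $y^{-1}$.

\begin{remark}
The algebras in parts (1)--(6) of \cite[Theorem 0.2]{FKMW} become skew polynomial rings at roots of unity after a change of variables. The algebra in part (7) has, after rescaling, the relations $u^2=v^2$, $tu=ut$, $tv=-vt$, and it is also a finite twist. To see this, let $T=D_8\times\ZZ_2$ be generated by the sign changes $a,b,\tau$ of $x_1,x_2,x_3$ and the transposition $s$ of $x_1$ and $x_2$. Define $\kk_cT$ by requiring these elements to square to $1$, with $ab=-ba$, $sa=bs$, $\tau a=a\tau$ and $\tau s=-s\tau$. Then $\kk_cT\cong M_4(\kk)$, and its centralizer in $P*_cT$ is generated by $u=x_1b+x_2a$, $v=(x_1b-x_2a)\tau$ and $t=x_3s(a+b)$.
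\end{remark}

For $\sigma\in\GL(V)$, the \emph{Zhang twist} $P^\sigma$ is the space $P$ with product $a*b=a\,\sigma^n(b)$ for $a\in P_n$. Twisting a graded algebra by an automorphism, or a multigraded algebra by a bicharacter, gives an equivalence of graded module categories and preserves AS regularity \cite{Z}.

\subsection{Semisimple representations}

The next lemma is proved by Linchenko's trace argument \cite{Li}. We need it in positive characteristic as well.

\begin{lemma}\label{lem:ss}
Let $F$ be an algebraically closed field. Let $H$ be a Hopf algebra of dimension $m$ over $F$ with a two-sided integral $\Lambda$ satisfying \eqref{eq:regchar}, and let $H$ act on $A$. Suppose that $\pi\colon A\to M_n(F)$ has semisimple image, and that $\operatorname{char}F$ is zero or exceeds $mn$. Then $\pi'=(\pi\otimes\id)\rho\colon A\to M_n(F)\otimes K$ has semisimple image.
\end{lemma}

\begin{proof}
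Let $\tau(a)$ be the trace of $\pi'(a)$ on $F^n\otimes K$, so that $\tau(a)=m\tr\pi(\Lambda\cdot a)$. Put $J=\{a:\tau(aA)=0\}$. This ideal contains the preimage of the radical of $\pi'(A)$. It is $H$-stable, because $\Lambda\cdot((h\cdot a)b)=\Lambda\cdot(a(S(h)\cdot b))$.

If $a\in J$, all positive powers of $\pi'(a)$ have trace zero, so $\pi'(a)$ is nilpotent. Since $\pi=(\id\otimes\epsilon)\pi'$, the ideal $\pi(J)$ of $\pi(A)$ is nil, and hence zero. For $a\in J$ and dual bases $h_i$, $h^i$ of $H$ and $K$, we obtain $\pi'(a)=\sum\pi(h_i\cdot a)\otimes h^i=0$.
\end{proof}

\begin{theorem}[Motzkin--Taussky \cite{MT}]\label{thm:MT}
Let $F$ be algebraically closed, of characteristic zero or greater than $n$. If every linear combination of $X,Y\in M_n(F)$ is diagonalizable, then $XY=YX$.
\end{theorem}

\section{Inner-faithful Hopf actions on domains}\label{sec:domains}

\subsection{Division algebras}

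The following proof is valid over any algebraically closed field of characteristic zero.

\begin{theorem}\label{thm:galois}
Let $H$ act inner-faithfully on a division $\kk$-algebra $D$. Then $D\#H$ is simple. Consequently $D/D^H$ is Hopf--Galois and $[D:D^H]=\dim H$.
\end{theorem}

\begin{proof}
The ring $E=D\#H$ is semisimple artinian \cite[Theorem 7.4.2]{Mo}, and the last assertion follows from its simplicity by \cite[Theorem 8.3.7]{Mo}. So we must show that every central idempotent of $E$ lies in $\kk$.

The Hopf algebra $K$ acts on $E$ by $f\cdot(y\#h)=\sum y\#h_{(1)}f(h_{(2)})$, with fixed ring $D$. Let $C$ be the center of $D$, and let $Z$ be the centralizer of $D$ in $E$. Then $Z$ is a $C$-algebra on which $K$ acts $C$-linearly. Elements of $Z$ that are independent over $C$ are independent over $D$: normalize one coefficient of a shortest relation to be $1$ and take commutators with elements of $D$. Hence $\dim_CZ\le\dim H$.

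\emph{Step 1: the trace form of $Z$ is nondegenerate.} Let $L_z$ denote left multiplication on $Z$, and put $\langle y,z\rangle=\tr_C L_{yz}$. We have $L_{f\cdot z}=\sum f_{(1)}L_zS(f_{(2)})$. As $S^2=\id$, this gives $\tr_CL_{f\cdot z}=\epsilon(f)\tr_CL_z$, and therefore $\langle f\cdot y,z\rangle=\langle y,S(f)\cdot z\rangle$. So the radical $J$ of the form, which is the Jacobson radical of $Z$, is $K$-stable.

It follows that $JE$ is a Hopf submodule of $E=D\otimes H$. By the fundamental theorem of Hopf modules, $JE=(JE\cap D)H$. If $J\neq0$, then $JE=E$, which is impossible because $J$ is nilpotent.

Let $x_i$, $y_i$ be dual bases of $Z$. The element $\sum x_i\otimes y_i\in Z\otimes_CZ$ corresponds to the identity of $\End_CZ$. It is therefore $K$-invariant, and $\sum zx_i\otimes y_i=\sum x_i\otimes y_iz$. Moreover $\sum x_iy_i=1$, since $\langle z,\sum x_iy_i\rangle=\tr_CL_z$ for all $z$.

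\emph{Step 2: every $\kk$-derivation $\delta$ of $C$ extends to a $K$-linear derivation $\tilde\delta$ of $Z$.} Since $K$ is split semisimple, $Z\cong C\otimes Z'$ as a $C\otimes K$-module, for some $K$-module $Z'$. Put $\nabla=\delta\otimes\id$ and
\[
c(y,z)=y\nabla(z)-\nabla(yz)+\nabla(y)z .
\]
This is a $C$-bilinear, $K$-linear Hochschild $2$-cocycle. The map $\theta(z)=\sum x_ic(y_i,z)$ is linear over $C$ and $K$, and
\[
y\theta(z)-\theta(yz)+\theta(y)z=\sum x_i\big(c(y_iy,z)-c(y_i,yz)+c(y_i,y)z\big)=c(y,z).
\]
So $\tilde\delta=\nabla-\theta$ is the required derivation.

\emph{Step 3: the constants.} Choose $\tilde\delta$ for every $\delta$, and let $Z_0$ be the intersection of their kernels. This is a $K$-stable $\kk$-subalgebra of $Z$. Derivations kill central idempotents, so $Z_0$ contains every central idempotent of $E$. The only elements of $C$ killed by all $\kk$-derivations are those of $\kk$. Applying the $\tilde\delta$ to a shortest relation therefore shows that $\kk$-independent elements of $Z_0$ are $C$-independent. Hence $\dim_\kk Z_0<\infty$.

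\emph{Step 4: $Z_0=\kk$.} In the natural action of $E$ on $D$, an element $z\in Z$ acts as right multiplication by $\pi(z):=z\cdot1$. So $\pi\colon Z\to D$ is an antihomomorphism. The image $\pi(Z_0)$ is a finite-dimensional $\kk$-subalgebra of a division algebra, and thus equals $\kk$.

Write $z\in Z_0$ as $\sum d_i\#h_i$, with the $h_i$ a basis of $H$. For each $f\in K$ we have $\sum d_if(h_i)=\pi(f\cdot z)\in\kk$. Therefore all $d_i$ lie in $\kk$. So $Z_0\subset H$, and each $z\in Z_0$ acts on $D$ as $\epsilon(z)$. Stability under $K$ says that $\Delta(Z_0)\subset Z_0\otimes H$, and so $Z_0\cap\ker\epsilon$ is a coideal. It generates a bi-ideal that kills $D$, and this is a Hopf ideal because $H$ is finite-dimensional. Inner-faithfulness now gives $Z_0=\kk$.
\end{proof}

\begin{remark}
Cuadra and Etingof \cite[Section 4]{CE} showed that if a Hopf algebra has a Hopf--Galois coaction on a division algebra of degree $n$, then its PI degree is at most $n^2$. By Theorem \ref{thm:galois}, this bound holds for $H^*$ whenever $H$ acts inner-faithfully on a domain of PI degree $n$. This answers \cite[Question 5.9]{EW1} in characteristic zero.
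\end{remark}

\subsection{Faithfulness and the rank over the fixed ring}

\begin{corollary}\label{cor:rank}
Let $H$ act inner-faithfully on an Ore domain $A$.
\begin{enumerate}
\item The ring $A\#H$ is prime, and $H$ acts faithfully on $A$.
\item If $A$ is noetherian and AS regular, then $A$ has rank $\dim H$ over $A^H$, and $\Hilb_A(t)/\Hilb_{A^H}(t)\to\dim H$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The action extends to the division ring of fractions $D$ by \cite[Theorem 2.2]{SV}. Taking common denominators shows that $A\#H$ is an order in the simple artinian ring $D\#H$, so it is prime. The module $A$ is isomorphic to the nonzero left ideal $(A\#H)\Lambda$, and is therefore faithful.

(2) Put $R=A^H$. For $y\in D$, the set $I=\{a\in A:(H\cdot y)a\subset A\}$ is a nonzero $H$-stable right ideal. So $\Lambda I$ is a nonzero right ideal of $A\#H$, with square $(\Lambda\cdot I)\Lambda I$. By primeness, $0\ne\Lambda\cdot I\subset I\cap R$. Thus every element of $D$ has a denominator in $R$. It follows that $D^H$ is the division ring of fractions of $R$ and that $D=A\otimes_RD^H$. The rank is then $\dim H$ by Theorem \ref{thm:galois}.

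The graded $R$-module $A$ is finitely generated and torsion-free, so it lies between two graded free modules of that rank. This gives the limit.
\end{proof}

A domain of finite Gelfand--Kirillov dimension is an Ore domain, so part (1) applies to every AS regular domain.

\begin{remark}\label{rem:degrees}
In the setting of part (2), suppose that $\Hilb_A(t)=\prod(1-t^{a_i})^{-1}$ and $\Hilb_{A^H}(t)=\prod(1-t^{d_i})^{-1}$. Then
\[
\prod d_i=(\dim H)\prod a_i .
\]
This is the Hilbert series form of \cite[Conjecture 0.3]{FKMW}. As stated there, the conjecture fails even when all $a_i=1$. Let $A$ be generated by $x$, $y$ and a central element $z$, with $xy-yx=z^2$, and let $\ZZ_2$ change the sign of $z$. This action goes back to \cite{KKZ1}. The fixed ring is the enveloping algebra of the Heisenberg Lie algebra, which is AS regular. It is minimally generated by $x$ and $y$, whose degrees have product $1\neq2$.
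\end{remark}

\section{Finite twists of polynomial rings}\label{sec:finite}

In this section $A$ is a finite twist of $P$, and $H$ acts inner-faithfully on $A$. Since $A$ is PI, the primeness of $A\#H$ used below also follows from \cite{LZ}.

\subsection{The smash product}

\begin{theorem}\label{thm:model}
There are a finite group $G\subset\GL(V)$ and a cocycle $c$ such that $A\#H$ is graded Morita equivalent to $P*_cG$. Moreover, for some irreducible projective representation $W$ of $G$,
\[
A^H\cong(P\otimes\End W)^G\quad\text{and}\quad|G|=(\dim W)^2\dim H .
\]
\end{theorem}

\begin{proof}
Put $B=M_n(A)$, which by \eqref{eq:matrix} is a crossed product of $P$ by a finite group. Let $H$ act on $B$ entrywise, and put $E=B\#H=M_n(A\#H)$. Then $E_0=M_n(H)$ is semisimple, and multiplication gives isomorphisms $P\otimes E_0\cong E\cong E_0\otimes P$.

For $\xi\in V^*$, let $\kk_\xi$ be the corresponding one-dimensional $P$-module. By the theorems of Clifford and Maschke, a finite-dimensional $B$-module is semisimple if and only if it is semisimple over $P$. In particular $L=\kk_\xi\otimes_PB$ is a semisimple right $B$-module. On $\kk_\xi\otimes_PE=L\otimes H$, the algebra $B$ acts by
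\[
(\ell\otimes h)b=\sum\ell(h_{(1)}\cdot b)\otimes h_{(2)},
\]
that is, through $\rho$ and a right action of $K$ on $H$. By Lemma \ref{lem:ss}, this module is semisimple over $B$, and hence over $P$.

Identify $\kk_\xi\otimes_PE$ with $E_0$, and let $\phi(\xi,v)\in\End E_0$ be the action of $v\in V$. The map $\phi$ is bilinear, and we have shown that all its values are diagonalizable. Consider the commutator $[\phi(\xi,v),\phi(\eta,w)]$. It vanishes for $\xi=\eta$ because $P$ is commutative, and for $v=w$ by Theorem \ref{thm:MT}. It is thus alternating in $(\xi,\eta)$ and in $(v,w)$, and so is unchanged when both pairs are swapped. But this swap also negates it. Hence all the $\phi(\xi,v)$ commute and can be diagonalized simultaneously:
\[
E_0=\bigoplus_{g\in\End V}E^g,\qquad E^g=\{\lambda\in E_0:\lambda v=g(v)\lambda\text{ for all }v\in V\}.
\]
As $E$ is a free right $P$-module, only invertible $g$ occur. Also $E^gE^h\subset E^{gh}$, so $E_0$ is graded by the group $\GL(V)$.

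Let $I$ be a graded ideal of $E_0$. Its annihilator $I'$ is a graded ideal, and $E_0=I\oplus I'$. Now $PI$ and $PI'$ are ideals of $E$ with product zero, and $E$ is prime by Corollary \ref{cor:rank}. So $E_0$ is graded simple. By the graded Wedderburn theorem \cite[Chapter 2]{EK}, there is an idempotent $f\in E^1$ such that $fE_0f$ is a graded division algebra and $E_0fE_0=E_0$. Since $\kk$ is algebraically closed, $fE_0f=\kk_cG$ for a finite subgroup $G\subset\GL(V)$. As $f$ commutes with $P$, we get $fEf=P*_cG$ and $EfE=E$. This is the Morita equivalence.

Let $e=e_{11}\Lambda\in E_0$, so that $eEe\cong A^H$. This idempotent is primitive in $E_0$, and so is conjugate in $E_0$ to a primitive idempotent of $fE_0f$. Now \eqref{eq:corner} gives the description of $A^H$. Finally, $(1-t)^d\Hilb_{A^H}(t)$ tends to $(\dim W)^2/|G|$ by Molien's formula, and to $1/\dim H$ by Corollary \ref{cor:rank}.
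\end{proof}

\subsection{The fixed rings}

When $\dim W=1$, the next result is the Chevalley--Shephard--Todd theorem.

\begin{proposition}\label{prop:GW}
Let $G\subset\GL(V)$ be finite, let $W$ be an irreducible projective representation of $G$, and put $R=(P\otimes\End W)^G$. Let $N$ be generated by the reflections in $G$ that act on $W$ as scalars. Then $(\dim W)^2\le|G/N|$, with equality if and only if $R$ has finite global dimension. In that case $R$ is a finite twist of $P^N$.
\end{proposition}

\begin{proof}
The subgroup $N$ is normal. After rescaling, we may regard $W$ as a unitary projective representation of $G/N$. So $(\dim W)^2\le|G/N|$, with equality exactly when $W$ is the only irreducible projective representation of $G/N$ with its cocycle. If equality holds, then $R=(P^N\otimes\End W)^{G/N}$ is a finite twist of the polynomial ring $P^N$, and so has finite global dimension.

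Conversely, suppose that $R$ has finite global dimension. For a projective representation $U$ with the same cocycle as $W$, consider the right $R$-module $\cM(U)=(P\otimes\Hom(W,U))^G$. Molien's formula reads
\begin{equation}\label{eq:molien}
\Hilb_{\cM(U)}(t)=\frac1{|G|}\sum_{g\in G}\frac{\overline{\chi_W(g)}\,\chi_U(g)}{\det(1-gt)}.
\end{equation}

\emph{Step 1: $\cM(U)$ is free of rank $\dim U/\dim W$.} A homogeneous system of parameters of $P^G$ is a central regular sequence on $R$ and on $\cM(U)$. Reduce the minimal free resolution of $\cM(U)$ modulo this sequence. The result is a finite minimal free resolution over a finite-dimensional connected algebra. It has length zero, since otherwise its last map would kill the socle. The rank is read off from \eqref{eq:molien}.

\emph{Step 2: $\chi_W(s)=0$ for every reflection $s\in G\setminus N$.} Let $\xi$ be a general point of the hyperplane of $V^*$ fixed by $s$. Its stabilizer $C$ is cyclic, say of order $r$. Let $x\in V$ define the hyperplane, and put $\delta=\det_V^{-1}$, so that $C$ acts on $x$ by $\delta^{-1}$. Restricting to the $C$-stable transversal line through $\xi$ gives a surjection $P\to\kk[x]/(x^r)$. By the Chinese remainder theorem on the orbit of $\xi$, the induced map
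\[
\cM(U)\longrightarrow\big(\kk[x]/(x^r)\otimes\Hom(W,U)\big)^C
\]
is onto. Call the target $\overline{\cM}_b$ when $U=W\otimes\delta^b$. By Step 1, each $\overline{\cM}_b$ is a cyclic module over the algebra $\overline{\cM}_0$.

Rescale the action of $C$ on $W$ to make it linear. For $a\in\ZZ/r$, let $W_a$ be the $\delta^a$-eigenspace, and put $w_a=\dim W_a$ and $\Sigma=\{a:w_a\ne0\}$. Writing $[y]\in\{0,\dots,r-1\}$ for the residue of $y$, we have
\[
\overline{\cM}_b=\bigoplus_{a,a'\in\Sigma}x^{[a'+b-a]}\Hom(W_a,W_{a'}).
\]
Let $\nu_b(a')$ be the element $a\in\Sigma$ that minimizes $[a'+b-a]$. Right multiplication keeps $a'$ fixed and cannot lower the exponent of $x$. So the summands with $a\ne\nu_b(a')$ span a submodule. The quotient is $\bigoplus_{a'}\Hom(W_{\nu_b(a')},W_{a'})$, on which $\overline{\cM}_0$ acts through $\prod_a\End W_a$. As this quotient is cyclic,
\[
\sum_{\nu_b(a')=a}w_{a'}\le w_a\qquad(a\in\Sigma).
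\]
Both sides add up to $\dim W$ as $a$ varies, so these are equalities.

Fix $a\in\Sigma$, and let $\ell\ge1$ be least with $a+\ell\in\Sigma$. Then $\nu_b(a')=a$ if and only if $a'+b\in\{a,\dots,a+\ell-1\}$. Letting $b$ vary, we find $w_y+\dots+w_{y+\ell-1}=w_a$ for all $y$, and hence $w_y=w_{y+\ell}$. So $\Sigma$ is a coset of the subgroup generated by $\ell$, and $w$ is constant on $\Sigma$. Therefore an element of $C$ either acts on $W$ as a scalar or has trace zero.

\emph{Step 3.} Let $U$ be an irreducible projective representation of $G/N$ with the same cocycle as $W$. Compute
\[
\Hilb_{\cM(U)}(t)-\frac{\dim U}{\dim W}\Hilb_R(t)
\]
by \eqref{eq:molien}. The terms with $g\in N$ cancel, and reflections outside $N$ contribute nothing by Step 2. The remaining terms are $O((1-t)^{2-d})$. Lemma \ref{lem:degzero} gives $\Hom_G(W,U)=\cM(U)_0\ne0$. Thus $U\cong W$, and $|G/N|=(\dim W)^2$.
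\end{proof}

\begin{theorem}\label{thm:CST}
Let $(G,W)$ be as in Theorem \ref{thm:model} and $N$ as in Proposition \ref{prop:GW}. Then $|N|\le\dim H$, and the following are equivalent.
\begin{enumerate}
\item $H$ is a reflection Hopf algebra for $A$.
\item $|N|=\dim H$.
\item $A^H$ is a finite twist of $P^N$.
\end{enumerate}
When they hold, the minimal generators of $A^H$ have the degrees of the reflection group $N$, and the product of these degrees is $\dim H$.
\end{theorem}

\begin{proof}
We have $|G/N|/(\dim W)^2=(\dim H)/|N|$. Apply Proposition \ref{prop:GW} and the observations following \eqref{eq:matrix}.
\end{proof}

\section{Skew polynomial rings with arbitrary parameters}\label{sec:skew}

Let $H$ act inner-faithfully on $A=\kk_\bq[x_1,\dots,x_d]$, and write $\rho(x_a)=\sum_ix_i\otimes u_{ia}$. The entries of the invertible matrix $(u_{ia})$ generate $K$.

\subsection{The relations of $H^*$}

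The algebra $A$ may have few finite-dimensional modules. As in \cite{CEW,EW2}, we obtain more by reducing modulo a prime. The prime must be chosen large compared with the orders of the reduced parameters.

\begin{proposition}\label{prop:rel}
For all $i,j,a,b$ we have $q_{ij}\,u_{ia}u_{jb}=q_{ab}\,u_{jb}u_{ia}$.
\end{proposition}

\begin{proof}
For $i=j$, take the coefficient of $x_i^2$ in $\rho(x_a)\rho(x_b)=q_{ab}\rho(x_b)\rho(x_a)$. Suppose now that the relation fails with $i\ne j$, and put $m=\dim H$.

Fix a basis of $K$. Choose a finitely generated subring $\mathfrak o\subset\kk$ over which the Hopf structure, $\Lambda$ and the entries of $(u_{ia})$ are defined. Enlarge it to contain $1/m$, a primitive $m$th root of unity, an $m$th root of each parameter, and the inverse of a nonzero coordinate of $q_{ij}u_{ia}u_{jb}-q_{ab}u_{jb}u_{ia}$. A finitely generated domain of characteristic zero embeds in the $p$-adic integers for infinitely many primes $p$ \cite{Ca}. So there is a homomorphism $\mathfrak o\to\mathbb F_p$.

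Change base to $F=\overline{\mathbb F}_p$, keeping the same notation. The relation still fails. Moreover $m$ divides $p-1$, and each parameter is an $m$th power in $\mathbb F_p^\times$. So all parameters are $n$th roots of unity for $n=(p-1)/m$, and $mn<p$.

Choose $e_1,e_2\in\GL_n(F)$ with $e_1^n=e_2^n=1$ and $e_1e_2=q_{ij}e_2e_1$. For $\xi\in F^2$, define $\pi_\xi\colon A\to M_n(F)$ by sending $x_i$ to $\xi_1e_1$, $x_j$ to $\xi_2e_2$, and the other variables to zero. Its image is spanned by a finite group of order prime to $p$, so it is semisimple. By Lemma \ref{lem:ss}, $(\pi_\xi\otimes\id)\rho$ makes $F^n\otimes K$ a semisimple $A$-module. Since $x_a$ is normal and $x_a^n$ is central, $x_a$ acts on each simple summand either as zero or with $n$th power a nonzero scalar. Thus
\[
X_a(\xi)=\xi_1\,e_1\otimes u_{ia}+\xi_2\,e_2\otimes u_{ja}
\]
is diagonalizable for every $\xi$. By Theorem \ref{thm:MT}, $F^n\otimes K=\bigoplus_\ell Y_\ell$, where $\ell$ runs over linear forms on $F^2$ and $X_a(\xi)$ acts on $Y_\ell$ as $\ell(\xi)$.

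We have $X_a(\xi)X_b(\xi)=q_{ab}X_b(\xi)X_a(\xi)$. So $X_b(\xi)Y_\ell\subset Y_{q_{ab}\ell}$ for general $\xi$, and hence for all $\xi$. It follows that
\[
(e_1\otimes u_{ia})(e_2\otimes u_{jb})=q_{ab}(e_2\otimes u_{jb})(e_1\otimes u_{ia}).
\]
This is the relation that was assumed to fail.
\end{proof}

\subsection{The fixed rings}

The group $\mu_\infty$ of roots of unity is divisible, so we may fix a decomposition $\kk^\times=\mu_\infty\times\Omega$. The group $\Omega$ is a $\QQ$-vector space. Write $q_{ij}=q'_{ij}\beta_{ij}$ accordingly, and put $A'=\kk_{\bq'}[x_1,\dots,x_d]$.

\begin{theorem}\label{thm:allq}
The matrix $(u_{ia})$ defines an inner-faithful action of $H$ on $A'$, and $A^H$ is AS regular if and only if $(A')^H$ is. In that case $A^H$ is a twist of $(A')^H$ by a bicharacter, and its minimal generators have the degrees of a reflection group in $\GL(V)$ of order $\dim H$.
\end{theorem}

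\begin{proof}
By Proposition \ref{prop:rel}, each $u_{ia}$ is normal in $K$. So it acts on a simple $K$-module $U$ either as zero or invertibly. If $u_{ia}$ and $u_{jb}$ are both invertible on $U$, taking determinants shows that $q_{ij}/q_{ab}\in\mu_\infty$. Thus
\begin{equation}\label{eq:beta}
u_{ia}U\ne0\ \text{ and }\ u_{jb}U\ne0\quad\Longrightarrow\quad\beta_{ij}=\beta_{ab}.
\end{equation}
As $K$ is semisimple, the relations of Proposition \ref{prop:rel} also hold with $\bq'$ in place of $\bq$. This gives the action on $A'$.

Extend $(\beta_{ij})$ to an alternating $\Omega$-valued form $\beta$ on $\QQ^d$, and let $X$ be the quotient by its radical. Both $A$ and $A'$ are $X$-graded, with $x_i$ of weight $\varepsilon_i$, the image of the $i$th basis vector.

Let $U$ be a simple $K$-module. Every row and every column of $(u_{ia})$ has an entry that is nonzero on $U$. For each $a$ choose such an entry $u_{i(a)a}$. Whenever $u_{jb}U\neq0$, \eqref{eq:beta} gives
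\[
\beta\Big(\sum c_a\varepsilon_{i(a)},\varepsilon_j\Big)=\beta\Big(\sum c_a\varepsilon_a,\varepsilon_b\Big)\qquad(c_a\in\QQ).
\]
Every $j$ and every $b$ occurs here. So $\pi_U(\varepsilon_a)=\varepsilon_{i(a)}$ defines an isometry of $X$ that is independent of the choices. Since $\Delta(u_{ia})=\sum_lu_{il}\otimes u_{la}$, every simple summand of $U\otimes U'$ gives the isometry $\pi_U\pi_{U'}$. Hence the $\pi_U$ form a finite group $\Pi$.

For $\pi\in\Pi$, let $z_\pi\in K$ be the central idempotent supported on the modules with $\pi_U=\pi$. The $z_\pi$ span a Hopf subalgebra dual to $\kk\Pi$, so $\kk\Pi$ is a Hopf quotient of $H$. For $h\in H$, define $h_\pi\in H$ by $f(h_\pi)=(z_\pi f)(h)$ for $f\in K$. The product $z_\pi u_{i_1a_1}\cdots u_{i_na_n}$ vanishes unless $\varepsilon_{i_k}=\pi(\varepsilon_{a_k})$ for all $k$. Therefore $h_\pi$ maps weight $y$ to weight $\pi(y)$, in both $A$ and $A'$.

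Suppose that $\Pi=1$. Then $H$ preserves the $X$-grading, and $A$, with its action, is the twist of $A'$ by the bicharacter $\beta^{1/2}$. So $A^H$ is the same twist of $(A')^H$. This twist changes neither regularity nor the degrees of minimal generators, and Theorem \ref{thm:CST} applies.

Suppose that $\Pi\ne1$. We show that $A^H$ is not AS regular; the same argument applies to $A'$. For $\pi\ne1$, the decomposition $X=X^\pi\oplus(1-\pi)X$ is orthogonal for $\beta$. So the alternating form $\beta$ is nondegenerate on $(1-\pi)X$, and $X^\pi$ has codimension at least two. Only $O(n^{d-2})$ monomials of degree at most $n$ therefore have weight in $X^\pi$. Only these contribute to the trace of $\Lambda_\pi$, whose eigenvalues lie in a fixed finite set. Hence
\[
\sum_n\tr(\Lambda_\pi\mid A_n)\,t^n=O\big((1-t)^{2-d}\big)\qquad(\pi\ne1).
\]
Let $Y$ be a nontrivial irreducible representation of $\Pi$, viewed as an $H$-module. Then
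\[
\dim\Hom_H(Y,A_n)=\tr(\Lambda\mid Y^*\otimes A_n)=\sum_{\pi\in\Pi}\chi_Y(\pi^{-1})\tr(\Lambda_\pi\mid A_n).
\]
So the Hilbert series of $\Hom_H(Y,A)$ differs from $(\dim Y)\Hilb_{A^H}(t)$ by $O((1-t)^{2-d})$. This module is zero in degree zero. By Lemma \ref{lem:degzero} and Corollary \ref{cor:rank} it is not free, and (F2) completes the proof.
\end{proof}

\section{The Hopf algebras $H(G,\sigma)$}\label{sec:Zhang}

Fix $\sigma\in\GL(V)$ and put $A=P^\sigma$. We use the graded twisting of Bichon, Neshveyev and Yamashita \cite{BNY1,BNY2}, who applied it to the quantum subgroups of $\GL_{q^{-1},q}(2)$ that contain a prescribed subgroup.

Let $\Gamma\subset\PGL(V)$ be a finite group normalized by $\sigma$, and let $\tilde\Gamma$ be its preimage in $\GL(V)$. The coordinate ring of $\tilde\Gamma$ is $\bigoplus_{n\in\ZZ}\cO_n$, where $\cO_n$ consists of the functions that are homogeneous of degree $n$. Each $\cO_n$ is a subcoalgebra of dimension $|\Gamma|$. Keep the coproduct, and for $f\in\cO_n$ define
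\[
(f*f')(g)=f(g)f'(\sigma^{-n}g\sigma^n),\qquad (Sf)(g)=f(\sigma^ng^{-1}\sigma^{-n}).
\]
This gives a Hopf algebra $\cO^\sigma$. The usual coaction $\rho_0(a)(g)=g(a)$ makes $A$ an $\cO^\sigma$-comodule algebra, because $g(a\,\sigma^n(b))=g(a)\,\sigma^n(\sigma^{-n}g\sigma^n(b))$.

\subsection{Inner-faithful Hopf actions on $P^\sigma$}

\begin{definition}\label{def:adm}
Let $G\subset\GL(V)$ be finite, and put $M=|G\cap\kk^\times|$. We call $G$ \emph{$\sigma$-admissible} if for every $g\in G$ there is $\lambda\in\kk^\times$ with
\[
\sigma^{-1}g\sigma\in\lambda G\qquad\text{and}\qquad\sigma^{-M}g\sigma^M=\lambda^Mg.
\]
Then $\chi(g)=\lambda^M$ is a character of $G$ that is trivial on scalars.
\end{definition}

For a finite group $G$, put $\tilde\Gamma=\kk^\times G$ and define a grouplike element $e\in\cO_M$ by $e(\lambda g)=\lambda^M$ for $g\in G$. Suppose that $\sigma$ normalizes $\tilde\Gamma$. Then $e$ commutes with $\cO_0$ exactly when each $\sigma^{-M}g\sigma^M$ is a scalar multiple $\chi(g)g$ of $g$. Given this, $e$ commutes with $\cO_1$ exactly when $e(\sigma^{-1}g\sigma)=\chi(g)e(g)$. So $G$ is admissible if and only if $\sigma$ normalizes $\tilde\Gamma$ and $e$ is central in $\cO^\sigma$. In that case we define
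\[
H(G,\sigma)=\big(\cO^\sigma/(e-1)\big)^* .
\]
The coalgebra $\cO_0\oplus\dots\oplus\cO_{M-1}$ maps isomorphically both onto $\cO^\sigma/(e-1)$ and onto the functions on $G$. Hence $H(G,\sigma)\cong\kk G$ as an algebra, and it is semisimple. It acts inner-faithfully on $A$, since products of $n$ matrix coefficients span $\cO_n$ for large $n$.

\begin{theorem}\label{thm:class}
Every inner-faithful action of a semisimple Hopf algebra $H$ on $P^\sigma$ is, up to an isomorphism of Hopf algebras, the action of $H(G,\sigma)$ for a unique $\sigma$-admissible group $G$.
\end{theorem}

\begin{proof}
Let $Q$ be the graded division ring of fractions of $A$. Its degree zero part is the field $F$ generated by the ratios $x/y$ with $x,y\in V$ and $y\ne0$. For homogeneous $a\ne0$, the element $\rho(a)$ is regular in $Q\otimes K$ by \cite[Theorem 2.2]{SV}, and hence invertible there. So $\rho$ extends to a graded coaction on $Q$.

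A semisimple Hopf action on a commutative domain factors through a group action \cite[Theorem 1.3]{EW1}. Thus there is a finite group $\Gamma$ of automorphisms of $F$ whose function algebra is a Hopf subalgebra of $K$. Writing $p_\gamma$ for its primitive idempotents, we have $\rho(f)=\sum_\gamma\gamma(f)\otimes p_\gamma$ for $f\in F$.

Apply $\rho$ to the identity $x=(x/y)*y$, and multiply on the left by $1\otimes p_\gamma$. For any linear functional $h$ on $K$, the endomorphism $\phi(x)=(\id\otimes h)\big((1\otimes p_\gamma)\rho(x)\big)$ of $V$ satisfies
\[
\phi(x)=\gamma(x/y)\,\phi(y).
\]
So $\phi$ is either zero or an element of $\GL(V)$ that induces $\gamma$. Some $\phi$ is nonzero, because $\rho(y)$ is invertible. Hence $\Gamma\subset\PGL(V)$. Choosing lifts $\tilde\gamma\in\GL(V)$, we get
\[
\rho(x)=\sum_\gamma\tilde\gamma(x)\otimes w_\gamma,\qquad 0\ne w_\gamma\in p_\gamma K.
\]
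Next apply $\rho$ to $x=y*\sigma^{-1}(x/y)$, and compare components in $Q\otimes p_\gamma Kp_\delta$. We find that $w_\gamma p_\delta\ne0$ forces $\gamma=\sigma\delta\sigma^{-1}$. So $\sigma$ normalizes $\Gamma$, and $w=\sum w_\gamma$ satisfies $wp_\delta=p_{\sigma\delta\sigma^{-1}}w$. The element $w$ is invertible, since $\rho(y)=\big(\sum\tilde\gamma(y)\otimes p_\gamma\big)(1\otimes w)$.

Let $\omega\in\cO_1$ take the value $1$ on every $\tilde\gamma$. Then $\cO^\sigma$ is a skew Laurent ring in $\omega$ over $\cO_0$, with the same commutation rule as $w$. So there is an algebra map $\Psi\colon\cO^\sigma\to K$ sending $\omega$ to $w$ and the indicator function of $\gamma$ to $p_\gamma$. It carries $\rho_0$ to $\rho$, and is therefore onto. It respects the coproduct on $\cO_0$ and on the matrix coefficients, hence on $\omega^{\pm1}$. So it is a Hopf algebra map. It is injective on each $\cO_n=\cO_0*\omega^{*n}$.

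Put $K_n=\Psi(\cO_n)$; each is a sum of simple subcoalgebras of $K$. If $K_i\cap K_j\ne0$, this subcoalgebra contains an element $f$ with $\epsilon(f)=1$, and then
\[
1=\sum f_{(1)}S(f_{(2)})\in K_jK_{-i}\subset K_{j-i}.
\]
As $K$ is finite-dimensional, there is thus a least $M>0$ with $1\in K_M$, and the sum $K_0+\dots+K_{M-1}$ is direct. Let $e\in\cO_M$ map to $1$. Injectivity on each $\cO_n$ shows that $e$ is grouplike and central. So $e$ is a character of $\tilde\Gamma$ whose kernel $G$ is admissible, and $K\cong\cO^\sigma/(e-1)$.

The data $\Gamma$, $M$ and $e$ depend only on the action. For the action of $H(G,\sigma)$ they give back $G$, which proves uniqueness.
\end{proof}

\subsection{The fixed rings}

\begin{theorem}\label{thm:Zhangfixed}
Let $G$ be $\sigma$-admissible. Then $H=H(G,\sigma)$ is a reflection Hopf algebra for $A=P^\sigma$ if and only if $G$ is a reflection group and $\sigma^M$ normalizes $G$. In that case $A^H$ is the subspace $P^G$ with the twisted product.
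\end{theorem}

\begin{proof}
Put $\psi=\chi^M$. Then $\sigma^M$ normalizes $G$ if and only if $\psi=1$. For $g\in G$ we have $e^{*k}(g)=\prod_{j<k}e(\chi(g)^jg)=\psi(g)^{\binom k2}$. Therefore
\[
A^H=\bigoplus_{k\ge0}\big\{a\in P_{kM}:g(a)=\psi(g)^{\binom k2}a\text{ for all }g\in G\big\}.
\]
If $\psi=1$, then, after dividing degrees by $M$, this is the Zhang twist of $P^G$ by $\sigma^M$. It is AS regular exactly when $G$ is a reflection group.

Suppose that $\psi\ne1$. Then $\psi$ is a grouplike element of $\cO_0$, and so defines a nontrivial one-dimensional $H$-module. Let $\cM\subset A$ be its isotypic component. It is given by the formula above with exponent $1+\binom k2$. Thus
\[
\Hilb_\cM(t)-\Hilb_{A^H}(t)=\frac1{|G|}\sum_{g\in G}\big(\psi(g)^{-1}-1\big)\sum_k\psi(g)^{-\binom k2}\tr(g\mid P_{kM})\,t^{kM}.
\]
If $\psi(g)\ne1$, then $g$ is conjugate to $\chi(g)g$ with $\chi(g)\ne1$. So $d\ge2$, and every eigenvalue of $g$ has multiplicity at most $d/2$. The inner sum is then $O((1-t)^{-d/2})$, which is $o((1-t)^{1-d})$ for $d\ge3$.

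For $d=2$ and $\psi(g)\neq1$, the integer $M$ is odd and $\psi(g)=-1$. The eigenvalues of $g$ are $\pm\alpha$, and $\alpha^{2M}=1$ because $g^2$ is a scalar in $G$. The inner sum equals $1/(1+t^{2M})$, which is again $o((1-t)^{1-d})$.

Since $\cM_0=0$, Lemma \ref{lem:degzero} shows that $\cM$ is not free. By (F2), $A^H$ is not AS regular.
\end{proof}

\begin{remark}
For $d\ge3$, no reflection is conjugate to a different scalar multiple of itself. So the reflection Hopf algebras for $P^\sigma$ are exactly the $H(G,\sigma)$ for which $G$ is a reflection group normalized by $\sigma$ and centralized by $\sigma^M$. In any dimension, the commutation rule for $w$ shows that $H(G,\sigma)$ is not a group algebra unless $\sigma$ centralizes the image of $G$ in $\PGL(V)$.
\end{remark}

\section{AS regular algebras of dimension two}\label{sec:two}

The AS regular algebras of dimension two generated in degree one are the algebras $P^\sigma$ with $d=2$. The matrix $\sigma=\diag(1,q)$ gives $\kk_q[u,v]$, and a Jordan block gives the Jordan plane. The defining relation determines the class $\bar\sigma\in\PGL_2(\kk)$. By Theorem \ref{thm:class}, isomorphism classes of inner-faithful semisimple Hopf actions on these algebras therefore correspond to conjugacy classes of admissible pairs $(G,\bar\sigma)$.

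We use the notation of Shephard and Todd for the reflection groups of rank two, and refer to \cite{LT} for their properties. We write $\mu_a$ for the group of $a$th roots of unity.

\begin{theorem}\label{thm:dim2}
The reflection Hopf algebras for AS regular algebras of dimension two generated in degree one are the $H(G,\sigma)$ acting on $P^\sigma$, where $(G,\bar\sigma)$ is conjugate to one of the following pairs.
\begin{enumerate}
\item $G$ is trivial and $\sigma$ is arbitrary.
\item $G=\mu_a\times\mu_b$ is diagonal. Either $\sigma$ is diagonal, or $a=b$ is even and $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
\item $G=G(m,p,2)$ is irreducible, so that $M=(m/p)\gcd(p,2)$, and $\sigma=\diag(1,q)$. Here $q^{2m/p}=1$ if $M$ is even, and $q^M=1$ if $M$ is odd.
\item $G=G(m,p,2)$ is irreducible, $M$ is even, and $\sigma=\left(\begin{smallmatrix}0&\alpha\\1&0\end{smallmatrix}\right)$ with $\alpha^m=1$.
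\item $G$ is one of $G_4,\dots,G_{22}$, the class $\bar\sigma$ normalizes $G$, and $\bar\sigma^M=1$.
\end{enumerate}
Up to isomorphism, case (5) gives exactly $54$ actions with $\bar\sigma\ne1$. Their Hopf algebras are neither commutative nor cocommutative.
\end{theorem}

\begin{proof}
For $d=2$, taking determinants shows that $\chi^2=1$. By Theorem \ref{thm:Zhangfixed}, we must find the admissible pairs in which $G$ is a reflection group and either $M$ is even or $\chi=1$. Note that $G$ is admissible with $\chi=1$ if and only if $\sigma$ normalizes $G$ and $\sigma^M$ centralizes it. Let $\Gamma$ be the image of $G$ in $\PGL_2(\kk)$, and assume $G\neq1$.

Suppose first that $G$ is diagonal or imprimitive. If $\Gamma$ is cyclic, or dihedral of order greater than four, its normalizer consists of monomial matrices. If $\Gamma$ is the Klein group, its normalizer is $S_4$ and $M\in\{2,4\}$. As $\bar\sigma^M$ centralizes $\Gamma$, the order of $\bar\sigma$ is then not three, so $\bar\sigma$ preserves one of the three systems of imprimitivity. In every case we may take $G$ and $\sigma$ to be simultaneously monomial, with $G$ in standard form.

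Let $\sigma=\diag(1,q)$. Diagonal elements of $G$ impose no condition. For antidiagonal $g$,
\[
\sigma^{-1}g\sigma=q^{-1}\diag(q^2,1)\,g,\qquad\sigma^{-M}g\sigma^M=q^{-M}\diag(q^{2M},1)\,g .
\]
So in Definition \ref{def:adm} we need $q^{2M}=1$ and $\lambda\in q^{-1}\mu_M$, and then $\diag(q^2,1)\in G$. For $G(m,p,2)$ these conditions amount to $q^{2m/p}=1$. Also $\chi(g)=q^M$. This gives (3) and the first half of (2).

Let $\sigma$ be antidiagonal, so that $\sigma^2$ is a scalar. If $M$ is odd, then $\sigma$ would have to centralize $G$, which it does not. If $M$ is even, the only condition is that $\sigma$ normalize $G$. This gives (4) and the second half of (2).

Finally let $G$ be primitive. Then $\Gamma$ is $A_4$, $S_4$ or $A_5$, and has trivial centralizer in $\PGL_2(\kk)$. So $\bar\sigma^M=1$ and $\chi=1$, which gives (5). The normalizer of $G$ in $\PGL_2(\kk)$ is $A_5$ for $G_{16},\dots,G_{22}$, and $S_4$ for $G_5$ and $G_7,\dots,G_{15}$. For $G_4$ and $G_6$ it is $A_4$: only one of the two $\Gamma$-orbits of four lines consists of reflecting lines, and $S_4$ exchanges these orbits. It remains to count the nontrivial conjugacy classes of the normalizer whose elements have order dividing $M$.
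\begin{center}
\smallskip
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
$G$&$G_4$&$G_5$&$G_6$&$G_7$&$G_8$&$G_9$&$G_{10}$&$G_{11}$&$G_{12}$&$G_{13}$\\
\hline\hline
$M$&2&6&4&12&4&8&12&24&2&4\\
\hline
Classes&1&3&1&4&3&3&4&4&2&3\\
\hline
\end{tabular}

\medskip
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|}
\hline
$G$&$G_{14}$&$G_{15}$&$G_{16}$&$G_{17}$&$G_{18}$&$G_{19}$&$G_{20}$&$G_{21}$&$G_{22}$\\
\hline\hline
$M$&6&12&10&20&30&60&6&12&4\\
\hline
Classes&3&4&3&3&4&4&2&2&1\\
\hline
\end{tabular}
\smallskip
\end{center}
The total is $54$. These Hopf algebras are not commutative because $G$ is not abelian. They are not cocommutative because $\bar\sigma$ does not centralize $\Gamma$.
\end{proof}

\begin{remark}
Earlier examples can be located in this list by their fixed rings. The reflection actions of $H_{2n^2}$ in \cite[Theorem 0.2]{FKMW} lie in case (3), with $G=G(n,1,2)$ and $q^2$ a primitive $n$th root of unity. The condition for odd $M$ matches the failure of regularity found in \cite[Section 3]{FKMW} for $A^+$ with $n$ odd. The two-dimensional reflection actions of $\mathcal A_{4m}$ and $\mathcal B_{4m}$ in that theorem have $G=G(2m,2m,2)$. The dual reflection groups of \cite{Cr1} lie in the second half of case (2).
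\end{remark}

\begin{thebibliography}{99}

\bibitem{BBJM} Y. Bazlov, A. Berenstein, E. Jones-Healey and A. McGaw, \emph{Twists of rational Cherednik algebras}, arXiv:2205.11971.

\bibitem{BN} J. Bichon and S. Natale, \emph{Hopf algebra deformations of binary polyhedral groups}, Transform. Groups \textbf{16} (2011).

\bibitem{BNY1} J. Bichon, S. Neshveyev and M. Yamashita, \emph{Graded twisting of categories and quantum groups by group actions}, Ann. Inst. Fourier \textbf{66} (2016).

\bibitem{BNY2} J. Bichon, S. Neshveyev and M. Yamashita, \emph{Graded twisting of comodule algebras and module categories}, arXiv:1604.02078.

\bibitem{BR} L. Buzaglo and D. Rogalski, \emph{Dual reflection groups for three-dimensional Artin--Schelter regular algebras}, arXiv:2609.31907.

\bibitem{Ca} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem{CKWZ} K. Chan, E. Kirkman, C. Walton and J. J. Zhang, \emph{Quantum binary polyhedral groups and their actions on quantum planes}, arXiv:1303.7203.

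\bibitem{Ch} C. Chevalley, \emph{Invariants of finite groups generated by reflections}, Amer. J. Math. \textbf{77} (1955).

\bibitem{Cr1} S. Crawford, \emph{Group coactions on two-dimensional Artin--Schelter regular algebras}, arXiv:2304.05937.

\bibitem{Cr2} S. Crawford, \emph{Dual reflection groups from solutions to the Yang--Baxter equation}, arXiv:2610.26042.

\bibitem{CE} J. Cuadra and P. Etingof, \emph{Finite dimensional Hopf actions on central division algebras}, arXiv:1508.01251.

\bibitem{CEW} J. Cuadra, P. Etingof and C. Walton, \emph{Semisimple Hopf actions on Weyl algebras}, arXiv:1409.1644.

\bibitem{EK} A. Elduque and M. Kochetov, \emph{Gradings on simple Lie algebras}, Amer. Math. Soc., 2013.

\bibitem{EW1} P. Etingof and C. Walton, \emph{Semisimple Hopf actions on commutative domains}, Adv. Math. \textbf{251} (2014), 47--61.

\bibitem{EW2} P. Etingof and C. Walton, \emph{Finite dimensional Hopf actions on algebraic quantizations}, arXiv:1605.00560.

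\bibitem{FKMW} L. Ferraro, E. Kirkman, W. F. Moore and R. Won, \emph{Three infinite families of reflection Hopf algebras}, arXiv:1810.12935.

\bibitem{FKMW2} L. Ferraro, E. Kirkman, W. F. Moore and R. Won, \emph{Semisimple reflection Hopf algebras of dimension sixteen}, arXiv:1907.06763.

\bibitem{KKZ1} E. Kirkman, J. Kuzmanovich and J. J. Zhang, \emph{Rigidity of graded regular algebras}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem{KKZ2} E. Kirkman, J. Kuzmanovich and J. J. Zhang, \emph{Shephard--Todd--Chevalley theorem for skew polynomial rings}, arXiv:0806.3210.

\bibitem{KKZ3} E. Kirkman, J. Kuzmanovich and J. J. Zhang, \emph{Nakayama automorphism and rigidity of dual reflection group coactions}, arXiv:1605.01958.

\bibitem{LR1} R. G. Larson and D. E. Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic $0$ are semisimple}, J. Algebra \textbf{117} (1988).

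\bibitem{LR2} R. G. Larson and D. E. Radford, \emph{Semisimple cosemisimple Hopf algebras}, Amer. J. Math. \textbf{110} (1988).

\bibitem{LT} G. I. Lehrer and D. E. Taylor, \emph{Unitary reflection groups}, Cambridge Univ. Press, 2009.

\bibitem{LZ} H. Li and R. Zhu, \emph{Pertinency, prime smash products, and Auslander isomorphisms for graded algebras}, arXiv:2612.03241.

\bibitem{Li} V. Linchenko, \emph{Nilpotent subsets of Hopf module algebras}, in: Groups, rings, Lie and Hopf algebras, Kluwer, 2003.

\bibitem{Mo} S. Montgomery, \emph{Hopf algebras and their actions on rings}, CBMS Regional Conf. Ser. in Math. 82, Amer. Math. Soc., 1993.

\bibitem{MT} T. S. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. \textbf{80} (1955), 387--401.

\bibitem{ST} G. C. Shephard and J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954).

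\bibitem{SV} S. Skryabin and F. Van Oystaeyen, \emph{The Goldie theorem for $H$-module algebras}, J. Algebra \textbf{305} (2006).

\bibitem{SZ} J. T. Stafford and J. J. Zhang, \emph{Homological properties of (graded) Noetherian PI rings}, J. Algebra \textbf{168} (1994).

\bibitem{Z} J. J. Zhang, \emph{Twisted graded algebras and equivalences of graded categories}, Proc. London Math. Soc. \textbf{72} (1996).

\end{thebibliography}

\end{document}
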